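# Korn's inequality and geometric rigidity for cracked bodies in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a rectifiable crack of finite area in a Lipschitz domain of $\mathbb R^n$. We show that, by adding cuts of area at most $\theta\,\mathcal H^{n-1}(K)$, one can split the cracked body into pieces on which Korn's inequality and the Friesecke–James–Müller rigidity estimate hold in every $L^p$, $1<p<\infty$. The constants do not depend on $K$, and there is no exceptional set. As applications we prove, in every dimension, the existence of quasistatic crack evolutions for the Francfort–Marigo model in linearized elasticity, and the linearization of nonlinear Griffith energies.

## 1. Introduction

Throughout, $n\ge2$ and $\mathcal H=\mathcal H^{n-1}$. A *crack* is a countably $(n-1)$-rectifiable Borel set of finite $\mathcal H$-measure. Inclusions between cracks are understood up to $\mathcal H$-null sets.

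Ebobisse [14] transferred Ambrosio's lower semicontinuity theorem [2] from $SBV$ to $SBD$, under a hypothesis on the jump measures. The obstacle he met recurs throughout variational fracture mechanics. The energy controls only the strain $e(u)$ and the area of the jump set $J_u$, and Korn's inequality fails on a cracked body. The basic question is whether $u$ is nevertheless close to a piecewise rigid motion, with an error controlled by the strain alone.

### Previous results

* **Zero strain.** Chambolle, Giacomini and Ponsiglione [9] proved that a strain-free map with a jump set of finite area is piecewise rigid.
* **Small cracks.** Cagnetti, Chambolle and Scardia [5], following [6] and earlier planar results, proved Korn's inequality in $GSBD^p$ outside an exceptional set of volume $C\mathcal H(J_u)^{n/(n-1)}$. For large cracks this set may be the whole body.
* **Arbitrary cracks, linear strain, $n=2$.** Friedrich [17] found a partition, of length at most $C(\mathcal H(J_u)+\mathcal H(\partial\Omega))$, and a piecewise infinitesimal rigid motion $a$ with $\|\nabla u-\nabla a\|_q\le C\|e(u)\|_2$ for $q<2$. He left the case $q=2$ open and described higher dimensions as out of reach. Friedrich and Solombrino [21] refined this estimate and proved existence of quasistatic crack growth in planar linearized elasticity.
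* **Arbitrary cracks, nonlinear strain, $n=2$.** Friedrich and Schmidt [20] proved a rigidity estimate for a modification of the deformation, assuming a uniform bound on its gradient. Friedrich [18] used it to linearize planar Griffith energies. In higher dimensions, linearization was obtained after adding a second-gradient term [19].

### New results

For a partition $\mathcal P=(P_j)$ into sets of finite perimeter, write $\partial\mathcal P=\bigcup_j\partial^*P_j$.

**Theorem 1.** *Let $\Omega\subset\mathbb R^n$ be a bounded connected Lipschitz domain, $K\subset\Omega$ a crack, and $\theta\in(0,1)$. There is a Caccioppoli partition $\mathcal P=(P_j)$ of $\Omega$ with*
$$\mathcal H\big((\partial\mathcal P\cap\Omega)\setminus K\big)\le\theta\,\mathcal H(K)$$
*such that the following hold for every $p\in(1,\infty)$ and every $j$, with $C=C(\Omega,p,\theta)$.*

*(a) If $u\in GSBD^p(\Omega)$ and $J_u\subset K$, then $u\chi_{P_j}\in GSBV^p(\Omega;\mathbb R^n)$, and there is an affine map $a_j$ with skew-symmetric gradient such that*
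$$\int_{P_j}|\nabla u-\nabla a_j|^p+|P_j|^{-p/n}\int_{P_j}|u-a_j|^p\le C\int_{P_j}|e(u)|^p .$$

*(b) If $y\in GSBV^p(\Omega;\mathbb R^n)$ and $J_y\subset K$, there is an affine map $r_j$ with $\nabla r_j\in SO(n)$ such that*
$$\int_{P_j}|\nabla y-\nabla r_j|^p+|P_j|^{-p/n}\int_{P_j}|y-r_j|^p\le C\int_{P_j}\operatorname{dist}^p(\nabla y,SO(n)).$$

The partition depends neither on the function nor on $p$. Both parts are new even in the plane, where (a) settles the critical exponent left open in [17]. For $K=\emptyset$ one recovers the classical inequalities.

For the applications, fix an open ball $U\supset\overline\Omega$ and a symmetric tensor $\mathbb C$ that is positive definite on symmetric matrices. For $h\in H^1(U;\mathbb R^n)$ set
$$\mathcal A(h)=\{v\in GSBD^2(U):v=h\text{ a.e. in }U\setminus\Omega\},$$
and write
$$\langle\xi,\zeta\rangle=\int_\Omega\mathbb C\xi:\zeta,\qquad \|\xi\|^2=\langle\xi,\xi\rangle,\qquad \mathcal E(v)=\tfrac12\|e(v)\|^2 .$$
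A pair $(u,\Gamma)$ is *stable for $h$* if $u\in\mathcal A(h)$, $\Gamma\subset\overline\Omega$ is a crack containing $J_u$, and
$$\mathcal E(u)\le\mathcal E(v)+\mathcal H(J_v\setminus\Gamma)\qquad\text{for all }v\in\mathcal A(h).$$

**Theorem 2 (quasistatic crack growth).** *Let $g\in W^{1,1}([0,T];H^1(U;\mathbb R^n))$, and let $(u_0,\Gamma_0)$ be stable for $g(0)$. There are pairs $(u(t),\Gamma(t))$, $0\le t\le T$, starting from $(u_0,\Gamma_0)$, such that $\Gamma(t)$ increases with $t$, each $(u(t),\Gamma(t))$ is stable for $g(t)$, and*
$$\mathcal E(u(t))+\mathcal H(\Gamma(t))=\mathcal E(u_0)+\mathcal H(\Gamma_0)+\int_0^t\langle e(u(s)),e(\dot g(s))\rangle\,ds .$$

This is the weak formulation of the Francfort–Marigo model [16], with no restriction on the crack geometry. A traction-free part of $\partial\Omega$ is handled by including it in $\Gamma_0$. Existence was known in the antiplane case [15], for energies controlling the full gradient [13], and for $n=2$ [21]. To my knowledge it was open for linearized elasticity with $n\ge3$.

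Next let $\Phi:\mathbb R^{n\times n}\to[0,\infty]$ be Borel and $C^2$ near $I$. Assume that $\Phi(I)=0$, that $\Phi(RF)=\Phi(F)$ for $R\in SO(n)$, and that $\Phi\ge c\operatorname{dist}^2(\cdot,SO(n))$ with $c>0$. Take $\mathbb C=D^2\Phi(I)$ and $g\in W^{1,\infty}(U;\mathbb R^n)$. Define
$$I_\varepsilon(y)=\varepsilon^{-2}\int_\Omega\Phi(\nabla y)+\mathcal H(J_y),\qquad I_0(u)=\mathcal E(u)+\mathcal H(J_u),$$
for $y\in GSBV^2(U;\mathbb R^n)$ with $y=\mathrm{id}+\varepsilon g$ in $U\setminus\Omega$, and for $u\in\mathcal A(g)$.

**Theorem 3 (linearization).** *As $\varepsilon\to0$, $\inf I_\varepsilon\to\min I_0$. If $I_\varepsilon(y_\varepsilon)-\inf I_\varepsilon\to0$, then along a subsequence there is a minimizer $u$ of $I_0$ with*
$$\varepsilon^{-1}\Big(\sqrt{\nabla y_\varepsilon^T\nabla y_\varepsilon}-I\Big)\rightharpoonup e(u)\ \text{ in }L^2(\Omega),\qquad\mathcal H(J_{y_\varepsilon})\to\mathcal H(J_u).$$

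### Method

The planar proof in [17] uses a decomposition into John domains. We ask much less of the pieces: a relative isoperimetric inequality and an upper density bound for the boundary. Section 3 produces such pieces by minimizing the area of the new cuts minus a small multiple of $\sum_j|P_j|^{(n-1)/n}$. Section 4 shows that these two scalar conditions already imply Korn's inequality and geometric rigidity. That step uses compactness, so the constants are not explicit.

## 2. Notation and quoted results

Put $\alpha=(n-1)/n$. We write $E^1$ for the set of density points of $E$ and $\partial^*E$ for its essential boundary. For bounded $E$, $\operatorname{Per}(E)=\mathcal H(\partial^*E)\ge|E|^\alpha$. The mean of $f$ over $Q$ is $(f)_Q$, and $T_s$ denotes componentwise truncation at $\pm s$. For the function spaces see [3, 12, 13]. The exponent $p$ means that the gradient (or strain) is in $L^p$ and the jump set has finite measure.

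A Caccioppoli partition of a bounded set $X$ satisfies $\sum_j\operatorname{Per}(P_j)<\infty$. We use the following facts from [3, §4.4]:

* $\mathcal H$-a.e. point of $X^1$ lies in some $P_j^1$ or in exactly two of the sets $\partial^*P_j$.
* $\mathcal H$-a.e. point of $\mathbb R^n$ lies in at most two of the $\partial^*P_j$.
* Partitions of $X$ with bounded total perimeter, ordered by decreasing volume, subconverge piece by piece in $L^1$ to a Caccioppoli partition.

We also use an elementary fact.

**(Aff)** If affine maps are bounded in $L^1$ on subsets of a fixed ball whose measures are bounded below, then their coefficients are bounded.

In the following statements, $V$ is a bounded Lipschitz domain.

**(T1)** (Ambrosio [3, Theorems 4.7, 4.8, 4.36].) Let $p>1$ and $v_k\in GSBV^p(V;\mathbb R^m)$, with $\|v_k\|_1+\|\nabla v_k\|_p+\mathcal H(J_{v_k})$ bounded. Then a subsequence converges a.e. to some $v\in GSBV^p$, with $\nabla v_k\rightharpoonup\nabla v$ in $L^p$. For every fixed crack $S$,
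$$\mathcal H(J_v\setminus S)\le\liminf_k\mathcal H(J_{v_k}\setminus S).$$
This form follows from lower semicontinuity on the open sets $V\setminus S'$, with $S'\subset S$ compact.

**(T2)** (Korn; Friesecke–James–Müller [22]; see [10] for all exponents.) Let $Q$ be a cube, $1<r<\infty$, and let $W$ be $SO(n)$ or the space $\mathrm{Skew}$ of skew-symmetric matrices. For $v\in W^{1,r}(Q;\mathbb R^n)$,
$$\|\nabla v-(\nabla v)_Q\|_{L^r(Q)}\le C(n,r)\|\operatorname{dist}(\nabla v,W)\|_{L^r(Q)}.$$

**(T3)** ([9, Theorems 1.1 and A.1].) Let $W$ be as in (T2). If $v\in SBV(V;\mathbb R^n)$, $\mathcal H(J_v)<\infty$ and $\nabla v\in W$ a.e., then $v$ is affine on each piece of a Caccioppoli partition.

**(T4)** ([7, Theorem 1.1].) For $u\in GSBD^p(V)$ there are bounded $u_k\in SBV^p(V;\mathbb R^n)$ with $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p$, and $\mathcal H(J_{u_k}\triangle J_u)\to0$.

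The next three results are needed only for Theorems 2 and 3.

**(T5)** ([8, Theorem 1.1].) Let $u_k\in GSBD^2(U)$, with $\|e(u_k)\|_2+\mathcal H(J_{u_k})$ bounded. Along a subsequence there are a set $Z$ and $u\in GSBD^2(U)$ such that:

* on $Z$, $|u_k|\to\infty$ and $u=0$;
* on $U\setminus Z$, $u_k\to u$ a.e. and $e(u_k)\rightharpoonup e(u)$ in $L^2$;
* $\mathcal H(J_u)\le\liminf_k\mathcal H(J_{u_k})$.

We then write $u_k\rightsquigarrow u$. If $u_k\in\mathcal A(h_k)$ and $h_k\to h$ in $H^1$, then $|Z\setminus\Omega|=0$ and $u\in\mathcal A(h)$.

**(T6)** (Jump transfer in $SBV$, [15, Theorem 2.1].) Let $w_k,w\in SBV^2(U)$, with $J_{w_k}\subset\overline\Omega$, $w_k\to w$ in $L^1$, and $|\nabla w_k|$ weakly convergent in $L^1$. For each $\varphi\in SBV^2(U)$ there are $\varphi_k\in SBV^2(U)$, equal to $\varphi$ outside $\overline\Omega$, with $\nabla\varphi_k\to\nabla\varphi$ in $L^2$ and
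$$\mathcal H\big((J_{\varphi_k}\setminus J_{w_k})\setminus(J_\varphi\setminus J_w)\big)\to0 .$$

**(T7)** ([11, Theorem 3.1].) For bounded $\varphi\in SBV^2(U;\mathbb R^n)$ there are bounded $\varphi_k\in SBV^2$ with $\nabla\varphi_k\in L^\infty$, such that $(\varphi_k,\nabla\varphi_k)\to(\varphi,\nabla\varphi)$ in $L^2$ and $\limsup_k\mathcal H(J_{\varphi_k})\le\mathcal H(J_\varphi)$.

## 3. Decomposition into cells

**Definition.** Let $0<\delta\le1\le M$. A *$(\delta,M)$-cell* is a pair $(P,\Gamma)$, where $P$ is a bounded set of positive measure and $\Gamma\supset\partial^*P$ is a crack, such that:

* **(A)** $\mathcal H(\Gamma\cap B_r(x))\le Mr^{n-1}$ for all balls;
* **(I)** $\mathcal H(\partial^*E\setminus\Gamma)\ge\delta\min(|E|,|P\setminus E|)^\alpha$ for all $E\subset P$ of finite perimeter.

This notion is invariant under translations and dilations. A bounded connected Lipschitz domain gives a cell $(\Omega,\partial\Omega)$.

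**Theorem 4.** *Let $(X,\Xi)$ be a $(\delta_0,M_0)$-cell, $K$ a crack, and $\theta\in(0,1)$. There is a Caccioppoli partition $\mathcal P=(P_j)$ of $X$ with*
$$\mathcal H\big(\partial\mathcal P\setminus(\Xi\cup K)\big)\le\theta\,\mathcal H(K)\tag{3.1}$$
*such that each $(P_j,\Gamma_j)$ is a $(\delta,M)$-cell, where*
$$\Gamma_j=\partial^*P_j\cup\big((\Xi\cup K)\cap P_j^1\big).$$
*The constants $\delta,M$ depend only on $n,\theta,\delta_0,M_0$. A piece $P_1$ of largest volume satisfies*
$$|X\setminus P_1|^\alpha\le4\delta_0^{-1}\mathcal H(K).\tag{3.2}$$

*Proof.* We use a large constant $L$ and a small constant $\eta$, both fixed in Step 5.

Let $Q_0$ be a half-open cube containing $\overline X$ in its interior. In this proof, "cube" means a half-open dyadic subcube of $Q_0$. Write $\ell(Q)$ for the side length, $w(Q)=\ell(Q)^{n-1}$, and $\mu(E)=\mathcal H(K\cap E)$. For a family $\mathcal S$ of cubes and a cube $R$, let $\mathcal S(R)$ consist of the maximal members of $\mathcal S$ strictly contained in $R$. Put
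$$s_{\mathcal S}(R)=\mu\Big(R\setminus\bigcup\mathcal S(R)\Big)+\sum_{Q\in\mathcal S(R)}w(Q).$$

**Step 1. Selecting cubes where the crack concentrates.** We claim that for $L\ge L_0(n)$ there is a family $\mathcal S$ with
$$\sum_{Q\in\mathcal S}w(Q)\le\frac{\mathcal H(K)}{L-1},\qquad s_{\mathcal S}(R)\le2Lw(R)\ \text{ for every cube }R.\tag{3.3}$$

Define $\mathcal S_k$ by going through the generations $k,k-1,\dots,0$ and selecting $R$ exactly when $s_{\mathcal S_k}(R)>Lw(R)$. This condition involves only smaller cubes.

Let $R$ have generation less than $k$. A child $R'$ contributes $w(R')$ to $s_{\mathcal S_k}(R)$ if it is selected, and $s_{\mathcal S_k}(R')\le Lw(R')$ otherwise. Hence $s_{\mathcal S_k}(R)\le2Lw(R)$. The same recursion gives, by induction,
$$s_{\mathcal S_k}(R)+(L-1)\sum_{Q\in\mathcal S_k,\ Q\subsetneq R}w(Q)\le\mu(R).$$
So $\mathcal S_k$ satisfies the first bound in (3.3). Also, each selected cube is *heavy*, meaning $\mu(Q)>Lw(Q)$.

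Pass to a subsequence along which membership of each cube in $\mathcal S_k$ is eventually constant, and let $\mathcal S$ be the limit family. The first bound persists.

Let $N_j$ be the union of the heavy cubes of generation greater than $j$. The upper $(n-1)$-density of $K$ is at most $1$ at $\mu$-a.e. point, so $\mu(N_j)\to0$ if $L\ge L_0(n)$. For large $k$, the families $\mathcal S_k$ and $\mathcal S$ agree up to generation $j$. Thus
$$\mu\Big(R\setminus\bigcup\mathcal S(R)\Big)-\mu(N_j)+\sum_{Q\in\mathcal S(R),\ \mathrm{gen}(Q)\le j}w(Q)\le s_{\mathcal S_k}(R)\le2Lw(R).$$
Letting $j\to\infty$ proves (3.3). We discard $Q_0$ from $\mathcal S$ if it was selected.

**Step 2. A first partition with bounded density.** For $R\in\mathcal S\cup\{Q_0\}$ put
$$D_R=(X\cap R)\setminus\bigcup\mathcal S(R),$$
$$\Sigma_R'=\partial R\cup\bigcup_{Q\in\mathcal S(R)}\partial Q\cup\Big((K\cap R)\setminus\bigcup\mathcal S(R)\Big),\qquad\Sigma_R=\Xi\cup\Sigma_R',$$
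omitting $\partial R$ when $R=Q_0$.

Since $\sum_{\mathcal S}|Q|<\infty$, almost every point lies in finitely many selected cubes. Hence the $D_R$ partition $X$. Moreover $\partial^*D_R\subset\Sigma_R$, $K\cap D_R^1\subset\Sigma_R$, and
$$\sum_R\mathcal H(\Sigma_R')\le\Big(1+\frac{4n}{L-1}\Big)\mathcal H(K).\tag{3.4}$$

For every ball $B$ of radius $r$ we have
$$\mathcal H(\Sigma_R\cap B)\le(M_0+C_nL)r^{n-1}.\tag{3.5}$$
If $r\ge\ell(R)$, this follows directly from (3.3). Otherwise, at most $C_n$ of the disjoint cubes $Q\in\mathcal S(R)$ with $\ell(Q)\ge r$ meet $B$. Their boundaries and $\partial R$ contribute at most $C_nr^{n-1}$. The rest of $\Sigma_R'\cap B$ has measure at most $2n\sum_Ts_{\mathcal S}(T)$, where $T$ runs over the at most $C_n$ cubes in $R$ that meet $B$ and satisfy $r\le\ell(T)<2r$. Now (3.3) gives (3.5).

**Step 3. A variational problem.** Fix $R$ with $|D_R|>0$, and write $D=D_R$, $\Sigma=\Sigma_R$. For Caccioppoli partitions $\mathcal P$ of $D$ define
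$$\mathcal F(\mathcal P)=\mathcal H(\partial\mathcal P\setminus\Sigma)-\eta\sum_j|P_j|^\alpha=\sum_jF(P_j),$$
where $F(E)=\frac12\mathcal H(\partial^*E\setminus\Sigma)-\eta|E|^\alpha$. We show that $\mathcal F$ has a minimizer if $\eta\le\eta_0(n)$.

We have
$$\sum_j|P_j|^\alpha\le\sum_j\operatorname{Per}(P_j)\le2\mathcal H(\partial\mathcal P\setminus\Sigma)+2\mathcal H(\Sigma).$$
So for $\eta\le1/4$, a minimizing sequence $\mathcal P^k$ has bounded total perimeter. Order its pieces by decreasing volume and pass to a limit $\mathcal P$. By (T1), $F(P_j)\le\liminf_kF(P_j^k)$ for each $j$. It remains to control the small pieces.

Fix $\tau>0$. Choose disjoint compact sets $S_1,\dots,S_m\subset\Sigma$, each contained in a rotated $1$-Lipschitz graph $G_i$ over $\mathbb R^{n-1}$, such that $S=\bigcup S_i$ satisfies $\mathcal H(\Sigma\setminus S)<\tau$. Flattening $G_i$ and reflecting each side gives the Sobolev inequality
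$$\|f\|_{1/\alpha}\le c_n|Df|(\mathbb R^n\setminus G_i)$$
for compactly supported $f\in BV(\mathbb R^n)$. Apply it to $\phi_i\chi_E$, where $(\phi_i)$ is a Lipschitz partition of unity on $\mathbb R^n$ with $\phi_i=1$ on $S_i$. Summing over $i$,
$$|E|^\alpha\le c_n\mathcal H(\partial^*E\setminus S)+C_\tau|E|.$$

If $|E|$ is small in terms of $C_\tau$, then $|E|^\alpha\le2c_n\mathcal H(\partial^*E\setminus S)$. For $4c_n\eta\le1$ this gives
$$F(E)\ge-\tfrac12\mathcal H\big(\partial^*E\cap(\Sigma\setminus S)\big).$$
Since $|P_j^k|\le|D|/j$, we obtain $\sum_{j>N}F(P_j^k)\ge-\tau$ for all large $N$, uniformly in $k$. Thus $\sum_{j\le N}F(P_j)\le\inf\mathcal F+\tau$. Letting $N\to\infty$ and $\tau\to0$ shows that $\mathcal P$ is a minimizer. Call it $\mathcal P_R$.

**Step 4. The pieces are cells.** Let $P$ be a piece of $\mathcal P_R$ and $E\subset P$. For $0\le a\le b$, concavity gives $a^\alpha+b^\alpha-(a+b)^\alpha\ge a^\alpha/n$. Splitting $P$ into $E$ and $P\setminus E$ cannot decrease $\mathcal F$, so
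$$\mathcal H\big((\partial^*E\cap P^1)\setminus\Sigma\big)\ge\frac\eta n\min(|E|,|P\setminus E|)^\alpha .$$
The crack associated with $P$ lies in $\partial^*P\cup\Sigma$. Hence (I) holds with $\delta=\eta/n$.

Next let $B$ be an open ball and $b=\mathcal H((\partial\mathcal P_R\cap B)\setminus\Sigma)$. Compare $\mathcal P_R$ with the partition formed by $D\cap B$ and the sets $P_j\setminus B$. This gives
$$b\le\mathcal H(\partial B)+\eta\sum_j|P_j\cap B|^\alpha\le\mathcal H(\partial B)+2\eta\big(b+\mathcal H(\Sigma\cap B)+\mathcal H(\partial B)\big).$$
Absorbing $2\eta b$ and using (3.5) proves (A).

**Step 5. The total cost.** Let $h_R=\mathcal H(\partial\mathcal P_R\setminus\Sigma_R)$. Compare $\mathcal P_R$ with the trivial partition of $D_R$. Every piece except a largest one has volume at most $|X|/2$, so (I) for $(X,\Xi)$ yields
$$h_R\le\eta\Big(\sum_j|P_j|^\alpha-|D_R|^\alpha\Big)\le\eta\sum_{j\ge2}|P_j|^\alpha\le\frac{2\eta}{\delta_0}\big(h_R+\mathcal H(\Sigma_R')\big).$$
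For $\eta\le\delta_0/4$ we get $h_R\le4\eta\delta_0^{-1}\mathcal H(\Sigma_R')$.

Let $\mathcal P$ consist of all pieces of all the $\mathcal P_R$. Then
$$\mathcal H\big(\partial\mathcal P\setminus(\Xi\cup K)\big)\le2n\sum_{Q\in\mathcal S}w(Q)+\sum_Rh_R .$$
By (3.3) and (3.4), this is at most $\theta\mathcal H(K)$ for $L$ large and $\eta$ small, depending only on $n,\theta,\delta_0$. In particular the total perimeter is finite. Finally, with the pieces of $\mathcal P$ ordered by volume,
$$|X\setminus P_1|^\alpha\le\sum_{j\ge2}|P_j|^\alpha\le2\delta_0^{-1}\mathcal H(\partial\mathcal P\setminus\Xi)\le4\delta_0^{-1}\mathcal H(K).\qquad\blacksquare$$

## 4. Rigidity on cells

### 4.1. Scalar estimates

For a $(\delta,M)$-cell $(P,\Gamma)$, let $\mathcal V(P,\Gamma)$ be the class of bounded $SBV$ functions on $\mathbb R^n$, scalar or vector valued, that vanish outside $P$ and have jump set in $\Gamma$.

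For scalar $w\ge0$ in this class, the coarea formula and (I) give
$$\int|\nabla w|=\int_0^\infty\mathcal H(\partial^*\{w>s\}\setminus\Gamma)\,ds\ge\delta\int_0^\infty\min\big(|\{w>s\}|,\,|P|-|\{w>s\}|\big)^\alpha ds.\tag{4.1}$$
In particular,
$$\delta\|w\|_{1/\alpha}\le\|\nabla w\|_1\qquad\text{if }|\{w>0\}|\le|P|/2.\tag{4.2}$$

Applying (4.2) to $w^p$ and using Hölder's inequality gives $\|w\|_p\le p\delta^{-1}|P|^{1/n}\|\nabla w\|_p$ for such $w$. Take $w=(v-c)_\pm\chi_P$, where $c$ is a median on $P$ of a scalar $v\in\mathcal V(P,\Gamma)$. We obtain
$$\|v-c\|_{L^p(P)}\le p\delta^{-1}|P|^{1/n}\|\nabla v\|_p.\tag{4.3}$$

For $x\in P^1$ put $m(r)=|P\cap B_r(x)|$. Condition (I), applied to $P\cap B_r(x)$, gives $m'\ge\delta\min(m,|P|-m)^\alpha$ a.e. Hence, up to a null set,
$$P\subset B\big(x,\,2n\delta^{-1}|P|^{1/n}\big).\tag{4.4}$$

### 4.2. Wells

We treat linear and nonlinear strains together. A *well* is a set of matrices of one of the forms
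$$\lambda\,(SO(n)-R)\quad(0\le\lambda<\infty),\qquad R\cdot\mathrm{Skew},$$
where $R\in SO(n)$. Wells have the following properties.

* **(W1)** Every well contains $0$. If $A\in W$ and $t>0$, then $t(W-A)$ is a well.
* **(W2)** The difference of two distinct elements of a well has rank at least $2$.
* **(W3)** Statements (T2) and (T3) hold for all wells, with a uniform constant in (T2).
* **(W4)** Every sequence of wells has a subsequence $W_k$ and a limit well $W$ in this sense: if $A_k\to A$ and $\operatorname{dist}(A_k,W_k)\to0$, then $A\in W$.

Properties (W1) and (W2) are elementary. For (W3), consider $v/\lambda+Rx$ or $R^Tv$, and note that $\{0\}\subset\mathrm{Skew}$.

For (W4), let $R_k\to R$ and $\lambda_k\to\lambda\in[0,\infty]$. Only $\lambda=\infty$ needs comment. If $A_k\in\lambda_k(SO(n)-R_k)$, then $B_k=R_k^TA_k$ satisfies $B_k+B_k^T=-\lambda_k^{-1}B_k^TB_k$. So any limit of $A_k$ lies in $R\cdot\mathrm{Skew}$.

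**Theorem 5.** *Let $(P,\Gamma)$ be a $(\delta,M)$-cell, $W$ a well, and $1<p<\infty$. For every $\mathbb R^n$-valued $u\in\mathcal V(P,\Gamma)$ with $\nabla u\in L^p$,*
$$\min_{A\in W}\|\nabla u-A\|_{L^p(P)}\le C(n,p,\delta,M)\,\|\operatorname{dist}(\nabla u,W)\|_{L^p(P)} .$$

The proof occupies the rest of this section.

### 4.3. Sequences with vanishing strain

**Lemma 6.** *Let $B$ be an open cube and $q>1$. Let $(P_k,\Gamma_k)$ be $(\delta,M)$-cells, $W_k$ wells, and $u_k\in\mathcal V(P_k,\Gamma_k)$. Assume that*
$$\sup_k\int_B|\nabla u_k|^q<\infty,\qquad\int_B\operatorname{dist}(\nabla u_k,W_k)\to0 .$$
*Then, along a subsequence, $\chi_{P_k}\to\chi_P$ and $\nabla u_k\to G$ strongly in $L^1(B)$, where $P\subset B$ and $G=0$ outside $P$. Up to a null set, $P$ is a countable union of sets $F$ with the following two properties:*

1. *$G$ is constant on $F$.*
2. *There are $w_k\in\mathcal V(P_k,\Gamma_k)$ with $0\le w_k\le1$, $w_k\to\chi_F$ in $L^1(B)$, and $\int_B|\nabla w_k|\to0$.*

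*Proof.* By (A), $\mathcal H(\Gamma_k\cap B)$ is bounded. This gives the compactness of $\chi_{P_k}$.

**Step 1. Reduction modulo $\mathbb Z^n$.** We use the coarea argument behind the piecewise Poincaré inequality (see [17]). For a component $f$ of $u_k$,
$$\int_0^1\sum_{m\in\mathbb Z}\mathcal H\big((\partial^*\{f>m+s\}\cap B)\setminus\Gamma_k\big)\,ds=\int_B|\nabla f| .$$
So for a suitable $s\in(0,1)$, the function $f-\lfloor f-s\rfloor$ belongs to $SBV(B)$, and its jump set outside $\Gamma_k$ has measure at most $\int_B|\nabla f|$.

Doing this for each component gives uniformly bounded $v_k\in SBV^q(B;\mathbb R^n)$ with
$$v_k-u_k\in\mathbb Z^n,\qquad\nabla v_k=\nabla u_k,\qquad\sup_k\mathcal H(J_{v_k})<\infty .$$
By (T1) we may assume that $v_k\to v$ a.e. and $\nabla v_k\rightharpoonup G:=\nabla v$ in $L^q(B)$, with $v\in SBV^q$ bounded.

**Step 2. Strong convergence.** We use Lipschitz truncation, as in [1, 2, 14]. Fix $1<r<q$. Choose $\varepsilon_k\to0$ with $|\{|v_k-v|>\varepsilon_k\}|\to0$. Let $z_k=T_{\varepsilon_k}(v_k-v)$, extended by zero outside $B$. Then $\nabla z_k$ is bounded in $L^q$, and
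$$|D^sz_k|(\mathbb R^n)\le C\varepsilon_k,\qquad\|\nabla z_k-(\nabla v_k-G)\|_{L^r(B)}\to0 .$$

Put $\lambda_k=\varepsilon_k^{-1/(q-1)}$. By the weak-type estimates, the maximal function of $|Dz_k|$ exceeds $\lambda_k$ on a set of measure at most
$$C(\varepsilon_k\lambda_k^{-1}+\lambda_k^{-q})\le C\lambda_k^{-q}.$$
Outside that set, $z_k$ agrees a.e. with a $C\lambda_k$-Lipschitz map $\zeta_k$ [3, Theorem 5.34]. After truncation we may assume that $\zeta_k\to0$ uniformly. Hölder's inequality gives $\int_B|\nabla\zeta_k-\nabla z_k|^r\le C\lambda_k^{r-q}$. Therefore
$$\|\nabla\zeta_k-(\nabla v_k-G)\|_{L^r(B)}\to0 .$$

Since $0\in W_k$, the functions $\operatorname{dist}(\nabla v_k,W_k)$ are bounded in $L^q(B)$. Hence they tend to zero in $L^r(B)$. On a fixed cube $Q\subset B$ we have $(\nabla\zeta_k)_Q\to0$. Applying (T2) with the well $W_k$ to $\zeta_k+(G)_Qx$ gives
$$\limsup_k\int_Q|\nabla\zeta_k|^r\le C\int_Q|G-(G)_Q|^r .$$
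Sum over a grid of cubes and let the mesh tend to zero. It follows that $\nabla\zeta_k\to0$, and hence $\nabla v_k\to G$, in $L^r(B)$.

**Step 3. The sets $F$.** By (W4), $G$ takes values in a well. By (T3) there is a Caccioppoli partition $(E_j)$ of $B$ with $v=a_j$ on $E_j$, where $a_j$ is affine with gradient $A_j$ in that well. Fix $i$ and put
$$F=P\cap\{v-a_i\in\mathbb Z^n\}.$$
Then $F\supset P\cap E_i$, and $G=A_i$ a.e. on $F$.

For $0<t<1$ let
$$\psi_t(z)=\big(1-t^{-1}\operatorname{dist}(z,\mathbb Z^n)\big)_+,\qquad w_{k,t}=\psi_t(u_k-a_i)\chi_{P_k}\in\mathcal V(P_k,\Gamma_k).$$
By periodicity, $w_{k,t}=\psi_t(v_k-a_i)\chi_{P_k}$ in $B$. Thus $w_{k,t}\to\psi_t(v-a_i)\chi_P$ in $L^1(B)$ as $k\to\infty$, and this limit tends to $\chi_F$ as $t\to0$. By Step 2,
$$\limsup_k\int_B|\nabla w_{k,t}|\le\sum_z\sum_j\frac{|A_j-A_i|}t\,\big|E_j\cap\{|a_j-a_i-z|\le t\}\big|.\tag{4.5}$$
Here $z$ runs over a fixed finite subset of $\mathbb Z^n$, because $v-a_i$ is bounded.

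If $A_j\ne A_i$, the set in (4.5) has measure $O(t^2)$ by (W2). So each term tends to zero as $t\to0$. The same set lies in a slab of width $2\sqrt n\,t/|A_j-A_i|$, and almost every section of $E_j$ parallel to the slab has area at most $\operatorname{Per}(E_j)$. So each term is at most $2\sqrt n\operatorname{Per}(E_j)$, which is summable.

By dominated convergence, the right side of (4.5) tends to zero as $t\to0$. Take $w_k=w_{k,t_k}$ with $t_k\to0$ sufficiently slowly. ∎

### 4.4. A local estimate

Put $\Lambda=2(4n/\delta)^n$. In the next lemma it is essential that $\Lambda$ does not depend on $\sigma$.

**Lemma 7.** *For $q>1$ and $\sigma>0$ there is $\gamma=\gamma(n,q,\delta,M,\sigma)>0$ with the following property. Let $(P,\Gamma)$ be a $(\delta,M)$-cell, $W$ a well, $u\in\mathcal V(P,\Gamma)$ and $\lambda>0$. If a cube $Q$ satisfies*
$$|2Q|\le|P|/2,\qquad(|\nabla u|^q)_{2Q}\le\lambda^q,\qquad(\operatorname{dist}(\nabla u,W))_{2Q}\le\gamma\lambda,$$
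*then $|Q\cap\{|\nabla u|>\Lambda\lambda\}|\le\sigma|Q|$.*

*Proof.* By scaling and (W1), we may take $Q=(-1,1)^n$ and $\lambda=1$. Suppose there are counterexamples with $\gamma_k\to0$, and apply Lemma 6 on $B=2Q$.

Let $F$ be one of the resulting sets, with $|F\cap Q|>0$. Let $\phi\ge0$ be Lipschitz with compact support in $B$. Since $|B|\le|P_k|/2$, inequality (4.2) applies to $\phi w_k$. In the limit,
$$\delta\|\phi\|_{L^{1/\alpha}(F)}\le\int_F|\nabla\phi| .$$

Choose $x\in F^1\cap Q$ and put $m(r)=|F\cap B_r(x)|$. Radial cutoffs $\phi$ give $m'\ge\delta m^\alpha$ a.e. on $(0,1)$. Hence $|F|\ge(\delta/n)^n$. Since $G$ is constant on $F$ and $\int_B|G|\le4^n$, we have $|G|\le\Lambda/2$ on $F$.

Thus $|G|\le\Lambda/2$ a.e. in $Q$. Strong convergence now gives $|Q\cap\{|\nabla u_k|>\Lambda\}|\to0$, a contradiction. ∎

### 4.5. Proof of Theorem 5

Normalize $|P|=1$ and fix $q\in(1,p)$. Put $g=|\nabla u|$ and $f=\operatorname{dist}(\nabla u,W)$. Both vanish outside $P$.

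**Step 1.** We prove
$$\|g\|_p\le C\big(\|f\|_p+\|g\|_q\big)\tag{4.6}$$
by a good-$\lambda$ argument in the spirit of [4]. Let $\mathcal M$ be the uncentered maximal operator over cubes, and let
$$\lambda>\lambda_0:=(2\cdot10^n)^{1/q}\|g\|_q.$$

For a.e. $x$ with $g(x)>\Lambda\lambda$, there is a largest cube $T_x$ centered at $x$ with $(g^q)_{T_x}=\lambda^q$. It satisfies $(g^q)_{10T_x}\le\lambda^q$ and $|10T_x|\le1/2$. By Vitali's lemma, choose disjoint cubes $T_i$ among these such that the $5T_i$ cover almost all of $\{g>\Lambda\lambda\}$.

Each $T_i$ lies in $\{\mathcal M(g^q)\ge\lambda^q\}$. Either Lemma 7 applies to $Q=5T_i$, or $T_i\subset\{\mathcal Mf>\gamma\lambda\}$. Therefore
$$|\{g>\Lambda\lambda\}|\le5^n\sigma\,|\{\mathcal M(g^q)\ge\lambda^q\}|+5^n|\{\mathcal Mf>\gamma\lambda\}| .$$
For $\lambda\le\lambda_0$ the left side is at most $1$. Multiply by $p\lambda^{p-1}$ and integrate. The maximal theorem in $L^{p/q}$ and in $L^p$ gives
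$$\Lambda^{-p}\|g\|_p^p\le\lambda_0^p+C_{n,p,q}\big(\sigma\|g\|_p^p+\gamma^{-p}\|f\|_p^p\big).$$
Choose $\sigma$ with $C_{n,p,q}\,\sigma\le\Lambda^{-p}/2$. Since $\|g\|_p<\infty$, this proves (4.6).

**Step 2.** Suppose the theorem fails. Using (W1), we subtract an optimal linear map on each cell and rescale. We obtain cells with $|P_k|=1$, wells $W_k$, and $u_k\in\mathcal V(P_k,\Gamma_k)$ such that
$$\min_{A\in W_k}\|\nabla u_k-A\|_{L^p(P_k)}=\|\nabla u_k\|_p=1,\qquad\|\operatorname{dist}(\nabla u_k,W_k)\|_p\to0 .$$
By (4.4), after translation all $P_k$ lie in a fixed cube $B$. Apply Lemma 6. The limit set satisfies $|P|=1$.

For each set $F$ of the lemma, inserting $w_k$ in (4.1) gives $\min(|F|,|P\setminus F|)=0$. So one of these sets is all of $P$, and $G=A\chi_P$ for a constant matrix $A$.

It follows that $\operatorname{dist}(A,W_k)\to0$. Choose $A_k\in W_k$ with $A_k\to A$. Then $\nabla u_k-A_k\chi_{P_k}\to0$ in $L^1$, and hence in $L^q$. Apply (4.6) to $(u_k-A_kx)\chi_{P_k}$ with the well $W_k-A_k$. We get $\|\nabla u_k-A_k\|_{L^p(P_k)}\to0$, contradicting the normalization. ∎

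## 5. Proof of Theorem 1

Apply Theorem 4 to the cell $(\Omega,\partial\Omega)$ and the crack $K$. Let $(P,\Gamma)$ be one of the resulting cells.

*Part (b).* Apply Theorem 5 with $W=SO(n)-I$ to $(T_ky-x)\chi_P$, and then apply (4.3). This gives the desired estimate for $T_ky$, with some rigid motions $r_k$. We have $T_ky\to y$ a.e. and $\nabla T_ky\to\nabla y$ in $L^p$. By (Aff) the $r_k$ are bounded, and we pass to the limit by Fatou's lemma.

*Part (a).* We do not yet know that $\nabla u\in L^p(P)$, so we use Theorem 4 a second time. Take $u_k$ from (T4). The cracks $K_k=J_{u_k}\setminus K$ satisfy $\mathcal H(K_k)\to0$. Apply Theorem 4 to the cell $(P,\Gamma)$ and the crack $K_k$, with parameter $1/2$. Let $(P^k,\Gamma^k)$ be a largest resulting cell. Its constants depend only on $\Omega$ and $\theta$, and $|P\setminus P^k|\to0$ by (3.2).

Now $u_k\chi_{P^k}\in\mathcal V(P^k,\Gamma^k)$. Theorem 5 with $W=\mathrm{Skew}$, together with (4.3), gives affine maps $a_k$ with skew-symmetric gradient such that $v_k=(u_k-a_k)\chi_{P^k}$ satisfies
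$$\|\nabla v_k\|_p+|P|^{-1/n}\|v_k\|_p\le C\|e(u_k)\|_{L^p(P)} .$$
Since $u_k$ converges in measure, (Aff) gives $a_k\to a$ along a subsequence. By (A), $\mathcal H(J_{v_k})$ is bounded. By (T1), the limit $(u-a)\chi_P$ belongs to $GSBV^p$ and satisfies the required estimate. ∎

## 6. Quasistatic crack growth

We begin with an approximation statement, which follows from Theorem 1 as in the planar case [17].

**Lemma 8.** *For $v\in\mathcal A(0)$ there are bounded $\varphi_m\in SBV^2(U;\mathbb R^n)\cap\mathcal A(0)$ with $e(\varphi_m)\to e(v)$ in $L^2$ and $\mathcal H(J_{\varphi_m}\setminus J_v)\to0$.*

*Proof.* Apply Theorem 1 in $U$ with $K=J_v$. The functions $T_s(v\chi_{P_1\cup\dots\cup P_N})$ belong to $SBV^2\cap\mathcal A(0)$. Their additional jump set has measure at most $\sum_{j>N}\operatorname{Per}(P_j)$. Let $s\to\infty$ and then $N\to\infty$. ∎

The next lemma is the ingredient that was missing for $n\ge3$.

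**Lemma 9 (jump transfer in $GSBD^2$).** *Let $\Gamma_*\subset\Gamma_k\subset\overline\Omega$ be cracks with $\sup_k\mathcal H(\Gamma_k)<\infty$. For each $i$ in a countable set, let $u_k^i\in\mathcal A(h_k^i)$, where $h_k^i$ converges in $H^1$ as $k\to\infty$. Assume that*
$$J_{u_k^i}\subset\Gamma_k,\qquad\sup_k\|e(u_k^i)\|<\infty,\qquad u_k^i\rightsquigarrow u^i .$$
*Put $\Gamma=\Gamma_*\cup\bigcup_iJ_{u^i}$. Then:*

1. *$\mathcal H(\Gamma)\le\liminf_k\mathcal H(\Gamma_k)$.*
2. *For each $v\in\mathcal A(0)$ there are $v_k\in\mathcal A(0)$ with $e(v_k)\to e(v)$ in $L^2$ and $\limsup_k\mathcal H(J_{v_k}\setminus\Gamma_k)\le\mathcal H(J_v\setminus\Gamma)$.*

*Proof.* By Lemma 8 we may assume that $v$ is bounded and in $SBV^2$. Fix $\theta\in(0,1)$. It suffices to show that every subsequence has a further subsequence along which both conclusions hold with an error $C\theta$ in the surface terms, where $C$ does not depend on $\theta$.

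**Step 1. Partitions with no interfaces outside $\overline\Omega$.** Apply Theorem 1 in $U$ to $\Gamma_k$. Order the pieces $P_j^k$ by volume and pass to a subsequence with $P_j^k\to P_j$.

The set $U\setminus\overline\Omega$ has finitely many components $O_m$, each a Lipschitz domain. Let $j(m)$ maximize $|P_j^k\cap O_m|$. This maximum is bounded below, because $\sum_j|P_j^k|^\alpha$ is bounded. So $j(m)$ is bounded in $k$, and we may take it independent of $k$.

For $j\ne j(m)$ we have $|P_j^k\cap O_m|\le|O_m|/2$. The relative isoperimetric and trace inequalities in $O_m$ give
$$\sum_{j\ne j(m)}\operatorname{Per}(P_j^k\cap O_m)\le C\sum_j\mathcal H(\partial^*P_j^k\cap O_m)\le C\theta,$$
since $\Gamma_k$ does not meet $O_m$.

Reassign all of $O_m$ to the piece with index $j(m)$. We obtain partitions $\tilde{\mathcal P}^k$, with $\tilde P_j^k\to\tilde P_j$, such that
$$\Gamma_k':=\Gamma_k\cup(\partial\tilde{\mathcal P}^k\cap U)\subset\overline\Omega,\qquad\mathcal H(\Gamma_k'\setminus\Gamma_k)\le C\theta .$$

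**Step 2. Scalar functions that detect the limit crack.** Let $Z^i$ be the divergence set in (T5) for $u_k^i$.

Suppose $|P_j\setminus Z^i|=0$. Then $j$ is none of the $j(m)$, because $|Z^i\setminus\Omega|=0$. Hence $\tilde P_j\subset P_j$, and $u^i=0$ on $\tilde P_j$.

Suppose instead $|P_j\setminus Z^i|>0$, and call such a pair $(i,j)$ *active*. By (Aff), the affine maps given by Theorem 1(a) for $u_k^i$ on $P_j^k$ are bounded in $k$. Thus $u_k^i\chi_{\tilde P_j^k}$ belongs to $GSBV^2$, and it is bounded in $L^2$ together with its gradient. Outside $\Omega$ we use here that $u_k^i=h_k^i$. In particular $|\tilde P_j\cap Z^i|=0$.

Consider the countably many scalar sequences
$$\chi_{\tilde P_j^k}\quad(\text{all }j),\qquad\arctan\big((u_k^i)_l\big)\chi_{\tilde P_j^k}\quad\big((i,j)\text{ active},\ 1\le l\le n\big).$$
Enumerate them as $(w_k^\nu)_k$, $\nu\in\mathbb N$. Each is uniformly bounded, has gradients bounded in $L^2$, has jump sets in $\Gamma_k'$, and converges in $L^1$ to some $w^\nu\in SBV^2(U)$. Since $\mathcal H$-a.e. point of $U$ lies in some $\tilde P_j^1$ or some $\partial^*\tilde P_j$,
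$$\bigcup_iJ_{u^i}\subset\bigcup_\nu J_{w^\nu}.$$

**Step 3. Conclusion.** Fix $N$. By Fubini's theorem, for a.e. $c\in\mathbb R^N$ the function $w=\sum_{\nu\le N}c_\nu w^\nu$ has $J_w=\bigcup_{\nu\le N}J_{w^\nu}$ up to a null set. Put $w_k=\sum_{\nu\le N}c_\nu w_k^\nu$. By (T1),
$$\mathcal H(J_w\setminus\Gamma_*)\le\liminf_k\mathcal H(\Gamma_k\setminus\Gamma_*)+C\theta .$$
Letting $N\to\infty$ proves the first conclusion.

For the second, choose $N$ with $\mathcal H(\Gamma\setminus(\Gamma_*\cup J_w))\le\theta$. Pass to a subsequence along which $|\nabla w_k|$ converges weakly, and apply (T6) to each component of $v$. We get $v_k\in\mathcal A(0)$ with $\nabla v_k\to\nabla v$ in $L^2$. Apart from a set whose measure tends to zero,
$$J_{v_k}\setminus\Gamma_k\subset(\Gamma_k'\setminus\Gamma_k)\cup\big(J_v\setminus(J_w\cup\Gamma_*)\big).$$
The right side has measure at most $\mathcal H(J_v\setminus\Gamma)+C\theta$. ∎

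### Proof of Theorem 2

We follow the time-discretization scheme of [15, 13, 21].

**Step 1. Discrete evolutions.** Let $t_i=iT/k$. Starting from $(u_0,\Gamma_0)$, let $u_i$ minimize $\mathcal E(v)+\mathcal H(J_v\setminus\Gamma_{i-1})$ over $\mathcal A(g(t_i))$, and set $\Gamma_i=\Gamma_{i-1}\cup J_{u_i}$. Minimizers exist by (T5) and Lemma 9(1). Each $(u_i,\Gamma_i)$ is stable for $g(t_i)$.

Let $\tau_k(t)$ be the largest grid point not exceeding $t$, and let $(u_k(t),\Gamma_k(t))$ be the pair at that grid point. Testing stability with $g(t_i)$ bounds $\|e(u_k(t))\|$ uniformly. Testing minimality with $u_{i-1}+g(t_i)-g(t_{i-1})$ and summing gives
$$\mathcal E(u_k(t))+\mathcal H(\Gamma_k(t))\le\mathcal E(u_0)+\mathcal H(\Gamma_0)+\int_0^{\tau_k(t)}\langle e(u_k(s)),e(\dot g(s))\rangle\,ds+o(1).\tag{6.1}$$
The error is at most $\sum_i\mathcal E(g(t_i)-g(t_{i-1}))$, which tends to zero by absolute continuity. Hence the nondecreasing functions
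$$m_k(t)=\mathcal H(\Gamma_k(t))+\int_0^{\tau_k(t)}\|e(\dot g(s))\|\,ds$$
are uniformly bounded.

For $s<t$ put $h=g(\tau_k(t))-g(\tau_k(s))$ and $z=u_k(s)+h-u_k(t)$. Then $z\in\mathcal A(0)$ and $J_z\subset\Gamma_k(t)$. Stability at time $t$ gives $\langle e(u_k(t)),e(z)\rangle=0$, so
$$\mathcal E(z)=\mathcal E(u_k(s)+h)-\mathcal E(u_k(t)).$$
Stability at time $s$ gives
$$\mathcal E(u_k(s))\le\mathcal E(u_k(t)-h)+\mathcal H(\Gamma_k(t)\setminus\Gamma_k(s)).$$
Together with the uniform bound on the strains, these imply
$$\|e(u_k(t))-e(u_k(s))\|^2\le C\big(m_k(t)-m_k(s)\big).\tag{6.2}$$

**Step 2. Passing to the limit.** By Helly's theorem, assume $m_k\to m$ pointwise. Let $D\subset[0,T]$ be countable and dense, containing $0$, $T$ and all discontinuities of $m$. By (T5) and a diagonal argument, $u_k(s)\rightsquigarrow u(s)\in\mathcal A(g(s))$ for all $s\in D$, with $u(0)=u_0$. For every $t$ define
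$$\Gamma(t)=\Gamma_0\cup\bigcup_{s\in D,\ 0<s\le t}J_{u(s)} .$$

Apply Lemma 9 to the cracks $\Gamma_k(t)$. Part 1 gives $\mathcal H(\Gamma(t))\le\liminf_k\mathcal H(\Gamma_k(t))$. For $v\in\mathcal A(g(t))$, apply part 2 to $v-g(t)$ and test discrete stability with $v_k+g(\tau_k(t))$. This gives
$$\limsup_k\mathcal E(u_k(t))\le\mathcal E(v)+\mathcal H(J_v\setminus\Gamma(t))\qquad\text{for all }v\in\mathcal A(g(t)).\tag{6.3}$$

If $t\in D$, take $v=u(t)$ in (6.3). Since (T5) gives $\langle e(u_k(t)),e(u(t))\rangle\to\|e(u(t))\|^2$, we conclude that $e(u_k(t))\to e(u(t))$ strongly in $L^2(\Omega)$.

If $t\notin D$, choose $s_l\in D$ with $s_l\uparrow t$. By (6.2) and the continuity of $m$ at $t$, both $e(u_k(t))$ and $e(u(s_l))$ converge strongly to the same field $\xi$. Define $u(t)\in\mathcal A(g(t))$ by $u(s_l)\rightsquigarrow u(t)$ along a subsequence. Lemma 9(1), with all cracks equal to $\Gamma(t)$, gives $J_{u(t)}\subset\Gamma(t)$. Also $e(u(t))=\xi\chi_{\Omega\setminus Z}$ in $\Omega$. Taking $v=u(t)$ in (6.3) forces $\xi=0$ on $Z$.

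Thus $e(u_k(t))\to e(u(t))$ strongly for every $t$, and (6.3) is the required stability. By (6.2), the bounded map $t\mapsto e(u(t))$ is continuous outside $D$.

**Step 3. Energy balance.** Put $E(t)=\mathcal E(u(t))+\mathcal H(\Gamma(t))$. Dominated convergence in (6.1) gives the inequality "$\le$" in the balance.

For $s<s'$ put $h=g(s')-g(s)$. Testing stability at time $s$ with $u(s')-h$ gives
$$E(s')-E(s)\ge\langle e(u(s')),e(h)\rangle-\mathcal E(h).$$
Sum over partitions of $[0,t]$ with mesh tending to zero. The terms $\mathcal E(h)$ sum to $o(1)$. The remaining sum converges to the work integral, by dominated convergence and the a.e. continuity of $e(u(\cdot))$. This gives "$\ge$". ∎

## 7. Proof of Theorem 3

**Upper bound.** Let $u\in\mathcal A(g)$. By Lemma 8, approximate $u-g$ by a bounded $\varphi\in SBV^2\cap\mathcal A(0)$. Transport $\varphi$ for a short time along a smooth vector field that is transversal to $\partial\Omega$ and points inward. This makes its support compact in $\Omega$, with an arbitrarily small change in $\nabla\varphi\in L^2$ and in $\mathcal H(J_\varphi)$. Then apply (T7) and multiply by a cutoff in $C_c^\infty(\Omega)$ equal to $1$ on that support.

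We obtain $\varphi\in SBV^2\cap\mathcal A(0)$ with $\nabla\varphi\in L^\infty$, such that $I_0(g+\varphi)$ exceeds $I_0(u)$ by as little as we wish. Taylor expansion and frame indifference give
$$I_\varepsilon(\mathrm{id}+\varepsilon(g+\varphi))\to I_0(g+\varphi).$$
Hence $\limsup_{\varepsilon\to0}\inf I_\varepsilon\le\inf I_0$.

**Lower bound.** Let $\varepsilon_k\to0$ and let $I_{\varepsilon_k}(y_k)$ converge to a finite limit. Put
$$G_k=\varepsilon_k^{-1}\Big(\sqrt{\nabla y_k^T\nabla y_k}-I\Big).$$
Then $|G_k|\le\varepsilon_k^{-1}\operatorname{dist}(\nabla y_k,SO(n))$, which is bounded in $L^2(U)$. Along a subsequence, $G_k\rightharpoonup G$ and $\mathcal H(J_{y_k})\to\beta$.

Outside a set of vanishing measure we have $\operatorname{dist}(\nabla y_k,SO(n))\le\varepsilon_k^{1/2}$, and there $\Phi(\nabla y_k)=\Phi(I+\varepsilon_kG_k)$. Taylor expansion and weak lower semicontinuity give
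$$\tfrac12\|G\|^2+\beta\le\lim_kI_{\varepsilon_k}(y_k).\tag{7.1}$$

Fix $\theta$ and apply Theorem 1(b) in $U$ with $K=J_{y_k}$. We obtain pieces $P_j^k$, converging along a subsequence to pieces $P_j$, and rigid motions $r_j^k$. If $|P_j\setminus\Omega|>0$, the boundary condition and (Aff) give $r_j^k-\mathrm{id}=O(\varepsilon_k)$. For those $j$ we replace $r_j^k$ by $\mathrm{id}$.

For each fixed $j$, the functions
$$v_j^k=\varepsilon_k^{-1}(\nabla r_j^k)^T(y_k-r_j^k)\chi_{P_j^k}$$
satisfy the hypotheses of (T1) with $p=2$. Their limits $v_j$ vanish outside $P_j$ and equal $g$ on $P_j\setminus\Omega$. On $P_j^k$ we have $\nabla y_k=\nabla r_j^k\,(I+\varepsilon_k\nabla v_j^k)$. So $G_k\chi_{P_j^k}-e(v_j^k)$ tends to zero in measure. It is also bounded in $L^2$, and hence $e(v_j)=G\chi_{P_j}$.

Define
$$u_{\theta,N}=\sum_{j\le N}v_j+g\sum_{j>N}\chi_{P_j}\in\mathcal A(g).$$
Applying (T1) to the vector $(v_j^k,\chi_{P_j^k})_{j\le N}$ gives $\mathcal H(J_{u_{\theta,N}})\le(1+\theta)\beta$. Also $e(u_{\theta,N})\to G$ in $L^2$ as $N\to\infty$.

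Let $\theta\to0$, choosing $N$ sufficiently large for each $\theta$, and apply (T5). We obtain $u\in\mathcal A(g)$ with $e(u)=G\chi_{U\setminus Z}$ and $\mathcal H(J_u)\le\beta$. By (7.1),
$$I_0(u)\le\tfrac12\|G\|^2+\beta\le\lim_kI_{\varepsilon_k}(y_k).$$

If the $y_k$ are almost minimizers, the right side is at most $\inf I_0$ by the upper bound. All the inequalities are then equalities. So $u$ minimizes $I_0$, the infima converge, $G=e(u)$ in $\Omega$, and $\beta=\mathcal H(J_u)$. ∎
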